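\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=0.92in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage[nameinlink,noabbrev,capitalise]{cleveref}
\usepackage{thmtools}
\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Definition,style=definition,sibling=theorem]{definition}
\declaretheorem[name=Remark,style=remark,sibling=theorem]{remark}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\title{Entire Solutions of Planar Variational Problems Are Affine\\
When the Flux Set Has More Than Four Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
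\maketitle

\begin{abstract}
Bernstein proved that entire minimal graphs over the plane are planes.  Which
other equations $\dv\nabla f(\nabla u)=0$ on $\R^2$, with $D^2f>0$, have
only affine entire solutions?  For $f(p)=g(|p|)$, Nitsche and Nitsche gave an
integral criterion for the existence of other solutions.  Bildhauer and Fuchs
excluded such solutions when $g$ has linear growth and
$\int^\infty tg''(t)\,dt<\infty$, and the case of general linear growth
remained open.  We prove that a smooth isotropic integrand has the Bernstein
property if and only if it has linear growth.  For arbitrary $f$, let $K$ be
the closure of $\nabla f(\R^2)$.  We prove that all entire solutions are
affine unless $K$ is a polygon with at most four sides, where a side at
infinity is counted and degenerate polygons are allowed.  Each of these
exceptional sets does occur in a counterexample.  Nothing is assumed about the
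size of $D^2f$ or the growth of the solution.  The differences between a
solution and its translates are harmonic for conductances that depend on the
solution.  An energy estimate and a Liouville argument show that the gradient
is constant or tends to infinity.  In the second case, the flux through two
level curves forces $K$ to be exceptional.
\end{abstract}

\section{Introduction}

In 1915, S.~Bernstein proved that every solution of the minimal surface
equation on the whole plane is affine \cite{Ber15}.  That equation is the case
$f(p)=(1+|p|^2)^{1/2}$ of
\begin{equation}\label{eq:EL}
\dv\nabla f(\nabla u)=0\qquad\text{on }\R^2 ,
\end{equation}
the Euler equation of $\int f(\nabla u)\,dx$.  For $f(p)=|p|^2$ the conclusion
is false.  The problem of deciding which equations behave like the first
example goes back to Bers \cite{Bers54}, Finn \cite{Fin54} and Jenkins
\cite{Jen61}.

Simon \cite{Sim77} extended Bernstein's theorem to all equations of mean
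curvature type, whose ellipticity is comparable to that of the minimal surface
equation.  Outside this class most of the work concerns isotropic integrands
$f(p)=g(|p|)$.  Nitsche and Nitsche \cite{NN59} constructed a non-affine entire
solution whenever
\begin{equation}\label{eq:nitsche}
\int_1^\infty\frac{\kappa(t)}{1+\kappa(t)}\,\frac{dt}{t}=\infty,
\qquad\text{where }\kappa(t)=\frac{t\,g''(t)}{g'(t)} .
\end{equation}
This integral converges if $g$ has linear growth, that is, if $g'$ is bounded.
So one asks whether linear growth implies Bernstein's theorem, and whether
\eqref{eq:nitsche} is necessary for its failure.  Farina, Sciunzi and
Valdinoci \cite{FSV08} proved Bernstein's theorem under a decay condition on
$g''$.  Bildhauer and Fuchs proved it for linear growth under additional
conditions on the solution \cite{BF24}, and without such conditions when
$\int^\infty tg''\,dt<\infty$ \cite{BF}.  For the model integrands with
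$g''(t)\asymp t^{-\nu}$ at infinity, the last result covers $\nu>2$ and
\eqref{eq:nitsche} covers $\nu\le1$.  The range $1<\nu\le2$ is left over.

We answer both questions, and we treat integrands with no symmetry and with
arbitrary growth.  The answer is expressed through the following set.

\begin{definition}\label{def:main}
A \emph{regular integrand} is a function $f\in C^2(\R^2)$ with $D^2f>0$
everywhere.  It has the \emph{Bernstein property} if every solution
$u\in C^2(\R^2)$ of \eqref{eq:EL} is affine.  Its \emph{flux set} $K_f$ is the
closed convex hull of $\nabla f(\R^2)$.

For a closed convex set $K\subset\R^2$ with non-empty interior, let
$\widehat K\subset\R^3$ be the closed convex cone generated by $K\times\{1\}$.
We call $K$ \emph{exceptional} if $\widehat K$ is the intersection of at most
four closed half-spaces.
\end{definition}

The bounded exceptional sets are the triangles and the quadrilaterals.  The
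unbounded ones are the plane, the half-planes, the strips, and the unbounded
polygons with at most four sides.  Here we count one extra side at infinity
when the two unbounded sides are not parallel.

\begin{theorem}\label{thm:main}
A regular integrand whose flux set is not exceptional has the Bernstein
property.  Conversely, every exceptional set is the flux set of a $C^\infty$
regular integrand that does not have the Bernstein property.
\end{theorem}

For bounded flux sets the equation need not be variational.

\begin{theorem}\label{thm:bounded}
Let $A\in C^1(\R^2;\R^2)$ be bounded, with $\xi\cdot DA(p)\xi>0$ for all $p$
and all $\xi\ne0$.  If $\dv A(\nabla u)=0$ has a non-affine solution
$u\in C^2(\R^2)$, then the closed convex hull of $A(\R^2)$ is a triangle or a
quadrilateral.
\end{theorem}

\begin{theorem}\label{thm:iso}
A $C^\infty$ regular integrand $f(p)=g(|p|)$ has the Bernstein property if and
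only if $g'$ is bounded.  Condition \eqref{eq:nitsche} is necessary for the
existence of a non-affine entire solution if $\kappa$ is bounded, but not in
general.
\end{theorem}

\begin{remark}[Examples and scope]\label{rem:scope}
(a) An isotropic integrand of linear growth has a disc as its flux set.  So it
has the Bernstein property even if it is only $C^2$.  This includes all
$\nu>1$ above.

(b) If $v_1,\dots,v_N$ are the vertices of a convex polygon, then this polygon
is the flux set of $f(p)=\log\sum_je^{p\cdot v_j}$.  So $f$ has the Bernstein
property for $N\ge5$.

(c) Linear growth is not necessary for anisotropic integrands.  The flux set
of $f(p)=\log\int_\R\exp(p_1s+p_2s^2-s^4)\,ds$ is bounded by a parabola, so
this integrand also has the Bernstein property.

(d) \Cref{thm:main} determines the flux sets that force the Bernstein
property.  It does not assert that the property fails for \emph{every}
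integrand with an exceptional flux set (\cref{rem:open}).
\end{remark}

\paragraph{Idea of the proof.}
The plan resembles Ferudun's proof that equilibria of inverse-square
repulsion on the line are arithmetic progressions \cite{Fer26}.  There, the
equation is subtracted from its translate, which makes the gaps harmonic for
conductances that depend on the unknown configuration.  The gaps have no a
priori bound.  This is overcome by an energy estimate whose cut-off is a
function of the position of a particle and not of its index, and a Liouville
theorem ends the proof.

We take the same first step, and the other two have analogues here.  The differences $u(\cdot+e)-u$ are harmonic
(\cref{lem:harmonic}).  A cut-off in the position $(x,u(x))$ bounds the area of
the graph with no information on $\nabla u$ (\cref{prop:energy}).  Since the
graph is a saddle surface, this gives $\nabla u$ finite energy on every set
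$\{|\nabla u|\le M\}$, and a Liouville argument applies
(\cref{lem:liouville}).  Unlike the gaps in \cite{Fer26}, our differences have
no sign, and the argument leaves a second possibility: $|\nabla u|\to\infty$
at infinity.  In that case the flux through the two level curves that pass
close to a saddle point is asymptotically as large as $K$ permits.  Their four
ends then show that $K$ has at most four extreme points.  A change of
variables reduces unbounded flux sets to bounded ones, and it also produces
the counterexamples.

\section{The differences are harmonic functions}\label{sec:diff}

In this section $A$ is as in \cref{thm:bounded}, and $u\in C^2(\R^2)$ solves
$\dv A(\nabla u)=0$.  Let $K$ be the closed convex hull of $A(\R^2)$, and let
$h(p)=\max_{\sigma\in K}\sigma\cdot p$.  Given a point $x_0$, put
$p_0=\nabla u(x_0)$.  Replace $u$ by $u(x_0+x)-u(x_0)-p_0\cdot x$ and $A$ by
$A(p_0+\cdot)-A(p_0)$.  This only translates $K$, and we obtain
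\begin{equation}\label{eq:norm}
u(0)=0,\qquad\nabla u(0)=0,\qquad A(0)=0 .
\end{equation}
We assume \eqref{eq:norm} from now on.  Since $DA(0)$ is invertible, $0$ is an
interior point of $K$.  Hence $h(p)\ge c_0|p|$ for some $c_0>0$.  Ellipticity
gives
\begin{equation}\label{eq:mono}
\bigl(A(p)-A(q)\bigr)\cdot(p-q)\ge0,\qquad\text{and in particular }
A(p)\cdot p\ge0 .
\end{equation}
We write $\Lambda=\sup|A|$, $W=(1+|\nabla u|^2)^{1/2}$ and $D_R=\{|x|<R\}$.

\begin{lemma}[The differences are harmonic]\label{lem:harmonic}
Let $v=u(\cdot+e)-u$ with $e\in\R^2$, or let $v=u$.  Then $\dv(c\nabla v)=0$
for a continuous matrix field $c$ with positive definite symmetric part.  On
the closure of a bounded open set, each of the functions $v$ and
$e\cdot\nabla u$ attains its maximum and its minimum on the boundary.
\end{lemma}

\begin{proof}
Subtract the equation at $x$ from the equation at $x+e$.  This gives the first
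claim with $c=\int_0^1DA(\nabla u+s\nabla v)\,ds$.  For $v=u$ take
$c=\int_0^1DA(s\nabla u)\,ds$.  Let $U$ be bounded and open, and let
$b>\max_{\partial U}v$.  The function $(v-b)_+$ has compact support in $U$.
Testing the equation with it shows that its gradient vanishes, so $v\le b$ in
$U$.  The minimum is treated in the same way.  Finally,
$(u(\cdot+se)-u)/s\to e\cdot\nabla u$ locally uniformly as $s\to0$.
\end{proof}

\begin{lemma}[The graph is a saddle]\label{lem:saddle}
We have $\det D^2u\le0$.  For every $M$ there is $C_M$ such that
$|D^2u|^2\le C_M|\det D^2u|$ on $\{|\nabla u|\le M\}$.
\end{lemma}

\begin{proof}
Let $e_1,e_2$ be orthonormal eigenvectors of $D^2u(x)$, with eigenvalues
$\lambda_1,\lambda_2$.  The equation reads $d_1\lambda_1+d_2\lambda_2=0$, where
$d_i=e_i\cdot DA(\nabla u(x))e_i>0$.  If $|\nabla u(x)|\le M$, then $d_1/d_2$
lies between two positive constants that depend only on $M$ and $A$.
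\end{proof}

\begin{lemma}[Large gradients carry almost maximal flux]\label{lem:saturation}
For every $\varepsilon\in(0,1)$ there is $M_\varepsilon>0$ such that
$A(p)\cdot p\ge(1-\varepsilon)h(p)$ whenever $|p|\ge M_\varepsilon$.
\end{lemma}

\begin{proof}
We have $h(p)=\sup_qA(q)\cdot p$.  By compactness of the unit circle, there is
a finite set $Q$ with $\max_{q\in Q}A(q)\cdot p\ge(1-\varepsilon/2)h(p)$ for
all $p$.  By \eqref{eq:mono}, $A(p)\cdot p\ge A(q)\cdot p-2\Lambda|q|$.  Hence
\[
A(p)\cdot p\ge(1-\varepsilon/2)h(p)-2\Lambda\max_{q\in Q}|q|,
\]
and the claim follows from $h(p)\ge c_0|p|$.
\end{proof}

\section{Saddle graphs, maps of finite energy and convex sets}\label{sec:tools}

The three lemmas of this section do not involve the equation.  For smooth
surfaces the first one is classical; see \cite{Har64}.  We prove it because our
graphs are only $C^2$.

\begin{lemma}[Total curvature]\label{lem:curvature}
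Let $u\in C^2(\R^2)$ satisfy $u(0)=0$ and $\det D^2u\le0$.  Suppose that
\[
\int_{D_R\cap\{|u|<R\}}W\,dx\le C_0R^2\qquad\text{for all }R\ge1 .
\]
Then $\int_{\R^2}|\det D^2u|\,W^{-3}\,dx\le8C_0$.
\end{lemma}

\begin{proof}
Fix $\rho\ge1$ and $R>r>\rho\max_{\overline D_\rho}W$.  Let $u_j$ be smooth
entire functions that converge to $u$ in $C^2_{\mathrm{loc}}$.  Let $\Sigma_j$
be the graph of $u_j$; it is a complete surface.  Denote its Gauss curvature by
$G_j$, its point over the origin by $o$, and its geodesic disc of radius $s$
about $o$ by $B_s$.  Then $B_R$ lies over $D_R$.  For large $j$, the part $E_j$
of $\Sigma_j$ over $D_\rho$ lies in $B_r$.  Since $\det D^2u\le0$, for large
$j$ we also have
\begin{equation}\label{eq:Gplus}
G_j<(\pi/R)^2\ \text{ over }\overline D_R,\qquad
\int_{\text{over }D_R}(G_j)_+<\pi .
\end{equation}

We claim that the injectivity radius at $o$ is at least $R$.  By the first
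inequality in \eqref{eq:Gplus}, $o$ has no conjugate point along a geodesic of
length at most $R$.  So, if the claim fails, Klingenberg's lemma
\cite[Chapter~13, Proposition~2.12]{dC92} gives a geodesic loop at $o$ formed
by two minimizing geodesics of length less than $R$.  This loop is simple, and
it bounds a disc that lies over $D_R$.  It has only one corner, so by
Gauss--Bonnet the disc has total curvature at least $\pi$.  This contradicts
\eqref{eq:Gplus}.

Let $L(s)$ be the length of $\partial B_s$.  In geodesic polar coordinates, for
$r\le s<R$,
\[
L'(s)=2\pi-\int_{B_s}G_j\ge-\int_{E_j}G_j ,
\]
again by \eqref{eq:Gplus}.  Two integrations give
$\operatorname{Area}(B_R)\ge-\frac12(R-r)^2\int_{E_j}G_j$.  For large $j$ the
disc $B_R$ lies over $D_R\cap\{|u|<2R\}$.  Letting $j\to\infty$, we obtain
\[
\frac12(R-r)^2\int_{D_\rho}|\det D^2u|\,W^{-3}\,dx\le4C_0R^2 .
\]
Now let $R\to\infty$, and then $\rho\to\infty$.
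\end{proof}

\begin{lemma}[Liouville alternative]\label{lem:liouville}
Let $F\in C^1(\R^2;\R^2)$.  Suppose that, for every $e\in\R^2$ and every closed
disc, $e\cdot F$ attains its maximum over the disc on the boundary circle.
Suppose also that $\int_{\{|F|\le M\}}|DF|^2\,dx<\infty$ for every $M$.  Then
either $F$ is constant, or $|F(x)|\to\infty$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Let $F$ be non-constant, and choose $\delta\in(0,1]$ such that $F(\R^2)$ has
diameter larger than $2\delta$.  Fix $M$, and let $\mu$ equal $|DF|^2$ where
$|F|\le M+2$ and $0$ elsewhere.  Choose $R_0$ with
\begin{equation}\label{eq:tail}
\int_{|x|>R_0}\mu\,dx<\frac{\delta^2}{32\pi}.
\end{equation}
We show that $|F(x)|\le M$ implies $|x|<13R_0$.

Let $y$ be a point nearest to $x$ with $|F(y)-F(x)|=\delta$, and put
$\rho=|x-y|$.  Then $|F|\le M+1$ on the disc of radius $\rho$ about $x$.  For
$\rho<s<2\rho$, the circle $S_s$ of radius $s$ about $y$ meets this disc, and
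it encloses both $x$ and $y$.  Apply the maximum principle with
$e=\pm(F(y)-F(x))$.  It shows that the curve $F(S_s)$ has diameter at least
$\delta$.  This curve contains a point of norm at most $M+1$, so its part in
$\overline D_{M+2}$ has length at least $\delta/2$.  By the Cauchy--Schwarz
inequality,
\[
\int_{S_s}\mu\,dl\ge\frac{(\delta/2)^2}{2\pi s}\ge\frac{\delta^2}{16\pi\rho}.
\]
By \eqref{eq:tail}, the radii $s\in(\rho,2\rho)$ for which $S_s$ misses
$\overline D_{R_0}$ have measure less than $\rho/2$.  The remaining radii
therefore have measure more than $\rho/2$, and they lie in an interval of
length $2R_0$.  Hence $\rho<4R_0$ and $|y|\le R_0+2\rho$.  So
$|x|\le R_0+3\rho<13R_0$.
\end{proof}

\begin{lemma}[Four directions]\label{lem:four}
Let $H$ be the support function of a compact convex set $Q\subset\R^2$ with $0$
in its interior.  Let $\beta_1,\alpha_1,\beta_2,\alpha_2$ be unit vectors, each
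obtained from the preceding one (cyclically) by a counterclockwise rotation.
Suppose that the four angles $\theta_k\ge0$ of these rotations have sum $2\pi$,
and that
\begin{equation}\label{eq:tight}
H(\alpha_i)+H(-\beta_j)\le H(\alpha_i-\beta_j)\qquad\text{for all }i,j .
\end{equation}
Then $Q$ is the convex hull of at most four points.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:tight} is positive, so $\alpha_i\ne\beta_j$.  Hence
$0<\theta_k<2\pi$ for all $k$.  Choose $q_{ij}\in Q$ with
$q_{ij}\cdot(\alpha_i-\beta_j)=H(\alpha_i-\beta_j)$.  By \eqref{eq:tight},
$q_{ij}\cdot\alpha_i=H(\alpha_i)$ and $q_{ij}\cdot(-\beta_j)=H(-\beta_j)$.
Since $H$ is sublinear, $H(x)=q_{ij}\cdot x$ on the convex cone $C_{ij}$
spanned by $\alpha_i$ and $-\beta_j$.

Join $-\beta_1,\alpha_1,-\beta_2,\alpha_2,-\beta_1$, in this order, by the
short arcs of the unit circle.  The signed lengths of these arcs are
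$\theta_k-\pi\in(-\pi,\pi)$, and their sum is $-2\pi$.  So the arcs cover the
circle, and the four cones $C_{ij}$ cover the plane.  Thus
$H(x)=\max_{i,j}q_{ij}\cdot x$ for all $x$, and $Q$ is the convex hull of the
$q_{ij}$.
\end{proof}

\section{The energy estimate and the proof for bounded flux}\label{sec:energy}

We return to the setting of \cref{sec:diff}.

\begin{proposition}\label{prop:energy}
There is $C_0$ such that $\int_{D_R\cap\{|u|<R\}}W\,dx\le C_0R^2$ for all
$R>0$.  Moreover, either $u$ is affine, or $|\nabla u(x)|\to\infty$ as
$|x|\to\infty$.
\end{proposition}

\begin{proof}
Let $\varphi_R(x)=\min\{1,\max\{0,2-|x|/R\}\}$ and
$T_R(u)=\max\{-R,\min\{u,R\}\}$.  Test the equation with $\varphi_RT_R(u)$.
Since $A(p)\cdot p\ge0$, we get
\[
\int_{D_R\cap\{|u|<R\}}A(\nabla u)\cdot\nabla u\,dx
\le-\int T_R(u)\,A(\nabla u)\cdot\nabla\varphi_R\,dx\le4\pi\Lambda R^2 .
\]
By \cref{lem:saturation} with $\varepsilon=1/2$, there is $C$ with
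$(1+|p|^2)^{1/2}\le C(1+A(p)\cdot p)$ for all $p$.  This proves the first
claim.  \Cref{lem:saddle,lem:curvature} now give
\[
\int_{\{|\nabla u|\le M\}}|D^2u|^2\,dx\le8C_0C_M(1+M^2)^{3/2}
\qquad\text{for every }M.
\]
By \cref{lem:harmonic}, we may apply \cref{lem:liouville} to $F=\nabla u$.
\end{proof}

Let $J$ be the counterclockwise rotation by $\pi/2$.  The field
$A(\nabla u)$ is divergence free, so there is a \emph{stream function}
$\psi\in C^2(\R^2)$ with $\nabla\psi=JA(\nabla u)$.  Let $H$ be the support
function of $JK$, so that $H(Jp)=h(p)$.  Since $\nabla\psi\in JK$,
\begin{equation}\label{eq:lip}
\psi(x)-\psi(y)\le H(x-y)\qquad\text{for all }x,y\in\R^2 .
\end{equation}

\begin{proof}[Proof of \cref{thm:bounded}]
Let $u$ be a non-affine solution.  We normalize as in \eqref{eq:norm} at a
point where $D^2u\ne0$.  By \cref{lem:saddle}, $D^2u(0)$ has one positive and
one negative eigenvalue.  By \cref{prop:energy}, $|\nabla u|\to\infty$ at
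infinity.

\emph{Step 1: two level curves.}  By Sard's theorem, which holds for $C^2$
functions of two variables, $u$ has arbitrarily small regular values $t>0$.
Fix a small one.  The eigenline of the positive eigenvalue contains a segment
$S=[z_1,z_2]$ through $0$, with $u(z_1)=u(z_2)=t$ and $0\le u<t$ between the
endpoints.  Let $\gamma_i$ be the component of $\{u=t\}$ through $z_i$.  If
$\gamma_i$ were a closed curve, then $u$ would be constant inside it by
\cref{lem:harmonic}, and $t$ would not be regular.  So $\gamma_i$ is a properly
embedded line.

The two curves are distinct.  Otherwise $S$ and an arc of $\gamma_1$ would form
a Jordan curve on which $u\ge0$.  Near $0$, the function $u$ takes negative
values on both sides of $S$, hence also inside this Jordan curve.  This
contradicts \cref{lem:harmonic}.

\emph{Step 2: the order of the ends.}  Orient $\gamma_i$ by the unit tangent
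$\tau=J\nabla u/|\nabla u|$, so that $u<t$ immediately to its left.  Let $R$ be
large.  Follow $\gamma_i$ from $z_i$ forwards and backwards until it first
meets $\partial D_R$, at $x_i^+$ and $x_i^-$ respectively.  We obtain two
disjoint crosscuts of $D_R$.  The segment $S$ joins them, meets them only at
its endpoints, and leaves each of them to the left.  So each crosscut lies to
the left of the other.  That is, $x_2^\pm$ lie on the counterclockwise arc from
$x_1^+$ to $x_1^-$, and $x_1^\pm$ lie on the counterclockwise arc from $x_2^+$
to $x_2^-$.  The counterclockwise order of the four points is therefore
\begin{equation}\label{eq:order}
x_1^-,\quad x_1^+,\quad x_2^-,\quad x_2^+ .
\end{equation}

\emph{Step 3: the flux.}  Fix $\varepsilon\in(0,1)$.  Outside a compact subarc
of $\gamma_i$ we have $|\nabla u|\ge M_\varepsilon$.  There
\cref{lem:saturation} gives
\[
\nabla\psi\cdot\tau=\frac{A(\nabla u)\cdot\nabla u}{|\nabla u|}
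\ge(1-\varepsilon)H(\tau).
\]
Integrate this inequality along the four ends.  By sublinearity, the integral
of $H(\tau)$ along an arc from $y$ to $x$ is at least $H(x-y)$.  So, for large
$R$,
\[
\psi(x_i^+)\ge(1-\varepsilon)H(x_i^+)-C_\varepsilon,\qquad
-\psi(x_j^-)\ge(1-\varepsilon)H(-x_j^-)-C_\varepsilon ,
\]
where $C_\varepsilon$ does not depend on $R$.  Adding these and using
\eqref{eq:lip}, we get
\begin{equation}\label{eq:almost}
(1-\varepsilon)\bigl(H(x_i^+)+H(-x_j^-)\bigr)\le H(x_i^+-x_j^-)+2C_\varepsilon
\qquad\text{for all }i,j .
\end{equation}

\emph{Step 4: the limit.}  Choose a sequence $R\to\infty$ along which
$x_i^+/R\to\alpha_i$, $x_j^-/R\to\beta_j$, and the four angles between
consecutive points in \eqref{eq:order} converge.  Divide \eqref{eq:almost} by
$R$, pass to the limit, and then let $\varepsilon\to0$.  The result is
\eqref{eq:tight}.  By \cref{lem:four}, $JK$ is the convex hull of at most four
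points.  Since $K$ has non-empty interior, it is a triangle or a
quadrilateral.
\end{proof}

\section{Unbounded flux and the counterexamples}\label{sec:shear}

Invertible affine maps act on flux sets without affecting the Bernstein
property.  Indeed, the integrand $f(L^{\mathsf T}p)+q\cdot p$ has the flux set
$LK_f+q$, and its solutions are the functions $u(L^{-1}x)$, where $u$ solves
\eqref{eq:EL}.  The next lemma extends this action to projective maps.  For
$a\in\R^2$ let $S_a(\sigma,t)=(\sigma,t+a\cdot\sigma)$, an invertible linear
map of $\R^3$.

\begin{lemma}[Projective change of variables]\label{lem:shear}
Let $f$ be a regular integrand, let $u\in C^2(\R^2)$ solve \eqref{eq:EL}, and
let $a\in\R^2$ and $b=Ja$.  Suppose that $m(p):=1+a\cdot\nabla f(p)$ is
positive for all $p$.  Suppose also that, for all $p$ and $x$, the functions
\begin{equation}\label{eq:diverge}
s\mapsto m(p+sa)\qquad\text{and}\qquad s\mapsto m(\nabla u(x+sb))
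\end{equation}
have infinite integral over each half-line.  Then $P(p)=p+f(p)a$ is a
diffeomorphism of $\R^2$, and $\tilde f=f\circ P^{-1}$ is a regular integrand
with
\begin{equation}\label{eq:newflux}
\nabla\tilde f(P(p))=\frac{\nabla f(p)}{m(p)},\qquad
\widehat{K_{\tilde f}}=S_a\widehat{K_f}.
\end{equation}
Equation \eqref{eq:EL} for $\tilde f$ has a solution $\tilde u\in C^2(\R^2)$
that is affine if and only if $u$ is.
\end{lemma}

\begin{proof}
We may assume $a\ne0$.  Let $\psi$ satisfy $\nabla\psi=J\nabla f(\nabla u)$,
and put $X(x)=x+\psi(x)b$.  The Jacobians of $P$ and $X$ are $m$ and
$1+b\cdot\nabla\psi=m(\nabla u)$.  The map $P$ preserves each line parallel to
$a$, and $X$ preserves each line parallel to $b$.  Their derivatives along
these lines are the functions \eqref{eq:diverge}.  So $P$ and $X$ are $C^2$
diffeomorphisms of $\R^2$.

Write $\sigma=\nabla f(p)$ and $B=DP^{-1}=I-a\sigma^{\mathsf T}/m$.  Then
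$\nabla\tilde f(P)=B^{\mathsf T}\sigma=\sigma/m$, which gives
\eqref{eq:newflux}.  Differentiating once more,
$D^2\tilde f(P)=m^{-1}B^{\mathsf T}D^2f\,B>0$.

Since $a\cdot b=0$, the $1$-form $\omega=P(\nabla u)\cdot dX$ equals
\[
\omega=du+f(\nabla u)\,a\cdot dx+(b\cdot\nabla u)\,d\psi .
\]
The exterior derivatives of the last two terms are
$-b\cdot\nabla[f(\nabla u)]\,dx_1\wedge dx_2$ and
$+b\cdot\nabla[f(\nabla u)]\,dx_1\wedge dx_2$.  So $\omega$ is closed, and
$\omega=d(\tilde u\circ X)$ for a function $\tilde u\in C^2(\R^2)$.  Thus
\[
\nabla\tilde u\circ X=P(\nabla u),
\]
and $\nabla\tilde u$ is constant exactly when $\nabla u$ is.  Finally,
$J\nabla f(\nabla u)\cdot dX=m(\nabla u)\,d\psi$.  By \eqref{eq:newflux}, this
says that $\nabla(\psi\circ X^{-1})=J\nabla\tilde f(\nabla\tilde u)$.  Hence
$\nabla\tilde f(\nabla\tilde u)$ is divergence free.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
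Suppose that $K=K_f$ is not exceptional, and let $u$ solve \eqref{eq:EL}.  A
closed convex set with non-empty interior that contains a line is the plane, a
half-plane or a strip.  So $K$ contains no line.  Hence there is a vector $a_0$
with $a_0\cdot\sigma\ge|\sigma|-C$ on $K$.  For a small positive multiple $a$
of $a_0$ we get
\[
1+a\cdot\sigma\ge\tfrac12+c|\sigma|\quad\text{on }K,\qquad\text{with }c>0 .
\]
So \cref{lem:shear} applies, and $\nabla\tilde f$ is bounded.  By
\eqref{eq:newflux}, $K_{\tilde f}$ is not exceptional, so it is neither a
triangle nor a quadrilateral.  By \cref{thm:bounded}, $\tilde u$ is affine, and
so is $u$.

Conversely, let $K$ be exceptional.  The function $u=x_1x_2$ solves
\eqref{eq:EL} for every integrand $f(p)=k_1(p_1)+k_2(p_2)$.  Such integrands
realize every product of two intervals as a flux set.  Up to affine maps, this
covers the plane, the half-planes and the strips.

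In the remaining cases $\widehat K$ is a pointed cone with three or four
facets.  Two such cones with the same number of facets are linearly equivalent.
(With four facets, the generators of the extreme rays can be scaled so that
$v_1+v_3=v_2+v_4$.)  Hence $\widehat K=T\widehat{I\times I}$ for an invertible
linear map $T$, where $I=[-1,\infty)$ or $I=[-1,1]$.  The last coordinate of
$T$ is a linear form that is positive in the interior of $\widehat{I\times I}$.
After scaling $T$, this form is $t+a\cdot\sigma$ for some $a$.  Then
$TS_a^{-1}$ preserves the last coordinate, so it is induced by an affine map of
the plane.  It therefore suffices to realize the cone
$S_a\widehat{I\times I}$, and we may assume $a\ne0$.

Take $f(p)=k(p_1)+k(p_2)$ and $u=x_1x_2$, where
\[
k'(s)=s+\sqrt{1+s^2}-1\quad\text{if }I=[-1,\infty),\qquad
k'(s)=\tfrac2\pi\arctan s\quad\text{if }I=[-1,1].
\]
In both cases $K_f=I\times I$ and $\dist(k'(s),\partial I)\ge c/(1+|s|)$ with
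$c>0$.  Choose $i$ with $a_i\ne0$.  Since $1+a\cdot\sigma\ge0$ on $I\times I$,
\[
m(p)\ge|a_i|\dist(k'(p_i),\partial I)\ge\frac{c|a_i|}{1+|p_i|}.
\]
Both $p+sa$ and $\nabla u(x+sb)$ are affine functions of $s$.  So the functions
\eqref{eq:diverge} have infinite integral over each half-line.
\Cref{lem:shear} now gives a $C^\infty$ integrand with the required flux set
and a non-affine entire solution.
\end{proof}

\begin{proof}[Proof of \cref{thm:iso}]
If $g'$ is bounded, then $K_f$ is a disc, and \cref{thm:main} applies.  Suppose
that $g'$ is unbounded.  Since $\kappa/t=(\log g')'$, this means that
\begin{equation}\label{eq:kappa}
\int_1^\infty\kappa(t)\,\frac{dt}{t}=\infty .
\end{equation}
We use the Legendre transform and separation of variables.  In polar
coordinates $p=te^{i\theta}$, the linear elliptic equation
$\tr(\cof D^2f\cdot D^2w)=0$ reads
\begin{equation}\label{eq:hodo}
w_{tt}+\kappa(t)\bigl(t^{-1}w_t+t^{-2}w_{\theta\theta}\bigr)=0,
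\end{equation}
and $\kappa(t)\to1$ as $t\to0$.

\emph{Step 1: a solution of \eqref{eq:hodo}.}  Solve the Dirichlet problem on
the unit disc with boundary values $\cos2\theta$.  The solution is smooth, and
by uniqueness and symmetry it has the form $w=\eta(t)\cos2\theta$.  The linear
ordinary differential equation for $\eta$ extends $w$ to the whole plane.
Smoothness gives $\eta(t)=ct^2+O(t^4)$.  In the sector $|\theta|<\pi/4$, $t<1$,
we have $w>0$ by the maximum principle, and $t^3\cos2\theta$ is a subsolution
for small $t$.  By comparison, $\eta(t)\ge c't^3$ for small $t$, with $c'>0$.
Hence $c>0$ and $\det D^2w(0)<0$.

\emph{Step 2: the gradient of $w$.}  Put $y=\eta'$ and $z=\eta/t$.  With a dot
for $t\,d/dt$, equation \eqref{eq:hodo} becomes
\[
\dot y=\kappa\,(4z-y),\qquad\dot z=y-z .
\]
The inequalities $0<z<y<4z$ hold for small $t$, because $y/z\to2$.  They
persist for all $t$, since $\dot y-\dot z=3\kappa z>0$ when $y=z$, and
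$4\dot z-\dot y=12z>0$ when $y=4z$.  Therefore
\[
\det D^2w=-t^{-2}\bigl(\kappa(4z-y)^2\cos^22\theta+4(y-z)^2\sin^22\theta\bigr)<0,
\]
and $|\nabla w|^2=y^2\cos^22\theta+4z^2\sin^22\theta\ge z^2$.

Both $y$ and $z$ increase.  If $z$ had a finite limit $z_\infty$, then the
equation for $\dot z$ would force $y\to z_\infty$.  Then $\dot y\ge z_\infty\kappa$
for large $t$, and $y\to\infty$ by \eqref{eq:kappa}, a contradiction.  So
$z\to\infty$.  Thus $\nabla w$ is a proper local diffeomorphism of $\R^2$, and
hence a diffeomorphism.

\emph{Step 3: conclusion.}  Define $u$ on $\R^2$ by
$u(\nabla w(p))=p\cdot\nabla w(p)-w(p)$.  At $x=\nabla w(p)$ we have
$\nabla u=p$ and $D^2u=(D^2w)^{-1}$.  So $u$ is not affine, and
\[
\tr(D^2f\cdot D^2u)=\frac{\tr(\cof D^2f\cdot D^2w)}{\det D^2w}=0 .
\]

We have shown that non-affine entire solutions exist exactly when
\eqref{eq:kappa} holds.  For bounded $\kappa$, this condition is equivalent to
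\eqref{eq:nitsche}.  To see that they differ in general, note that any smooth
positive $\kappa$ with $\kappa=1$ near $0$ comes from a smooth regular
integrand.  For $t\ge1$ let $\kappa(t)=t^{-1}+\sum_{j\ge1}b_j(\log t)$, where
$b_j\ge0$ is smooth, has integral $1$, and is supported in $[j,j+2^{-j}]$.
Then \eqref{eq:kappa} holds, while the integral in \eqref{eq:nitsche} is at
most $2$.
\end{proof}

\section{Remarks}\label{sec:remarks}

\begin{remark}[The role of recurrence]\label{rem:recurrence}
In \cite{Fer26} the cut-off is inserted directly into the energy of the Doob
transform by the gaps, and recurrence follows.  The direct analogue here would
use a cut-off in $(x,u)$ in the energy with conductances
$(\partial_eu)^2D^2f(\nabla u)$.  The area of the graph controls this energy
only under bounds on $D^2f$ like those satisfied by the minimal surface
integrand.  This is why we apply the cut-off to the equation itself and pass
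through the total curvature.  Recurrence is then needed only where the gradient
is bounded, and there it is the recurrence of the Euclidean plane.  It appears
in \cref{lem:liouville} as the length--area estimate of Courant and Lebesgue.
The example $u=x_1x_2$ shows that the second alternative of
\cref{prop:energy} does occur.
\end{remark}

\begin{remark}[What the proof uses]\label{rem:uses}
(a) Quantitative ellipticity is used only on bounded sets of gradients, in
\cref{lem:saddle}.  For large gradients we use only \eqref{eq:mono} and the
bound on $A$.

(b) The variational structure is used only in \cref{sec:shear}.

(c) The dimension is used in \cref{sec:tools} and in the topology of the level
curves.  In dimension four, Bernstein's theorem fails even for uniformly
elliptic parametric integrands \cite{MY24}.
\end{remark}

\begin{remark}[Exceptional flux sets]\label{rem:open}
We do not know whether some integrand with an exceptional flux set has the
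Bernstein property.  None does among the smooth isotropic integrands
(\cref{thm:iso}) or among those of the form $k_1(p_1)+k_2(p_2)$.
\end{remark}

\paragraph{Related work.}
Several ingredients are classical.  The truncation in \cref{prop:energy} is the
usual area estimate for minimal graphs; see \cite[Chapter~16]{GT01}.  Comparing
the increments of a stream function with distances is the method of Finn
\cite{Fin54} and of Jenkins and Serrin \cite{JS66}.  For the minimal surface
equation, $\psi$ is the maximal graph of Calabi's correspondence \cite{Cal70}.
\Cref{lem:shear} applies a linear map of $\R^3$ to the graph of $\psi$, in
analogy with the Lorentz invariance of maximal surfaces.  The hodograph method
used for \cref{thm:iso} goes back to Chaplygin, and that part of the theorem
refines \cite{NN59}.  De Silva and Savin \cite{DS10} studied the regularity of
minimizers whose gradient is confined to a polygon, which is the situation of
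$\psi$ when $K$ is a polygon.

Circle packings give a discrete relative of the problem.  Hua and Zhou
\cite{HZ24} observed that the differences of the logarithmic radii of a locally
univalent hexagonal packing are harmonic.  Doyle's conjecture, which states
that these logarithmic radii are affine, was recently proved in \cite{Doy26}.
On the square grid the corresponding statement fails, by an example of Schramm
\cite{Sch97} that is the discrete form of $x_1x_2$.  We use none of these
results.

\paragraph{Scope.}
\Cref{thm:iso} settles the Bernstein problem for smooth isotropic integrands in
the plane.  \Cref{thm:main} settles it for every regular integrand whose flux
set is not exceptional, and shows that no further flux set can be added.
Individual integrands with exceptional flux sets, degenerate integrands and
higher dimensions are not treated in general.  To our knowledge the three
theorems are new; the closest earlier results that we know are those of
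\cite{Sim77,NN59,BF}.

\paragraph{Use of AI tools.}
This note, including its proofs, was produced by an AI system.  No step relies
on a computer calculation.

\end{document}
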